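\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\scri}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\W}{\mathcal W}
\newcommand{\Lie}{\mathcal L}
\newcommand{\hg}{\hat g}
\newcommand{\oM}{\overline M}
\newcommand{\ms}{\mathsf s}
\newcommand{\md}{\mathsf d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sky}{sky}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

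\title[Inverse scattering for the Einstein equations]{Inverse scattering problems for the Einstein vacuum equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the scattering of gravitational waves from past to future null infinity determines a vacuum space-time up to isometry. The space-time coincides with a Kerr solution near space-like infinity and has a smooth piece of future null infinity. Elsewhere it is unknown: it may radiate, have non-trivial topology, and contain several black holes. The data are scattering functionals, which give the part of the outgoing radiation field that is trilinear in three incoming radiation fields. We construct these functionals in spite of the singularity that the mass creates at space-like infinity. We then show that their values in a single direction of observation determine the topology, the differentiable structure and the metric of the whole causally accessible region. No matter fields or sources are used, and nothing is assumed about trapping, conjugate points or stability.
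\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: inverse scattering problems}

A gravitational wave sent towards a system of black holes is partly absorbed and partly scattered back to infinity. We ask whether the scattered radiation determines the space-time. The waves obey the Einstein vacuum equation $\Ric(g)=0$, so the unknown metric is both the medium and the field.

Kurylev, Lassas and Uhlmann \cite{KLU} discovered that the non-linear interaction of waves can be used to find a time-dependent Lorentzian metric. For Einstein's equations their method has been applied to near field measurements. Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} determined the conformal class of a solution of the Einstein--scalar field system, and the metric in vacuum regions. Uhlmann and Wang \cite{UW} determined the metric under a linearization stability condition, and \cite{LUW} used electromagnetic sources. In these works the observer controls matter sources and measures the fields in an open subset of the space-time.

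For measurements at infinity, Alexakis, Isozaki, Lassas and Tyni \cite{AILT} introduced scattering functionals for a semilinear wave equation. They proved that these determine the conformal type of a space-time with an asymptotically Minkowskian infinity. Hintz, S\'a Barreto, Uhlmann and Zhang \cite{HSUZ} treated a different class of conformal compactifications. In both papers the wave is a test field on a fixed metric. The space-times of \cite{AILT} have zero mass, and so are not expected to solve Einstein's equations with reasonable matter. That paper points to the difficulty of scattering from past null infinity for Einstein's equations. It also sketches an extension of its semilinear theory to space-times that are Schwarzschild near space-like infinity. We know of no earlier inverse scattering theorem for the Einstein equations.

Such a theorem must first make sense of its data. Every point of future null infinity has space-like infinity in its past, and the conformal structure is singular there when the mass is not zero. The waves change the mass, and their tails in general spoil the smoothness of future null infinity, see \cite{Keh,KK}. The outgoing radiation is also defined only up to a choice of asymptotic frame. Our first goal is to single out a part of the scattering data that is free of these problems. Our second goal is to show that this part answers the following question.

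\medskip
\noindent{\it Inverse scattering problem:} Does the way in which a vacuum space-time turns incoming gravitational radiation into outgoing radiation determine the space-time outside its black holes?

\subsection{Space-times with a Kerr infinity}

Consider a Kerr metric with parameters $m,a$, Boyer--Lindquist coordinates $t,r$ and tortoise coordinate $r_*$. Put $x=1/r$ and
\[
v=t+r_*+(a^2+1)x,\qquad u=t-r_*-(a^2+1)x .
\]
The last terms make $du$ and $dv$ time-like for large $r$. The metric $x^2g_{\rm Kerr}$ extends smoothly to past null infinity in the ingoing Kerr coordinates $(v,x,\omega)$, $\omega\in\Sp^2$. It extends to future null infinity in the outgoing coordinates $(u,x,\omega)$. For $R$ large compared with $m$ and $a$, let
\[
\K=\{v>R,\ u<-R\},
\]
including the adjacent parts of both null infinities. This is a neighborhood of the space-like infinity $i_0$, which is not itself a point of $\K$.

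\begin{definition}\label{def:kerr}
A smooth four-dimensional space-time $(M,g)$ with $\Ric(g)=0$ has a Kerr infinity if it has a conformal completion $\oM=M\cup\scri^-\cup\scri^+$ as follows. The metric $\hg=\Omega^2g$ is smooth on $\oM$, we have $\Omega=0$ and $d\Omega\ne0$ on $\scri^\pm$, and:
\begin{enumerate}[(i)]
\item $\K$ is a causally convex open subset of $\oM$, on which $g=g_{\rm Kerr}$ and $\Omega=x$. The set $\scri^-$ is the past null infinity of $\K$. The set $\scri^+\simeq\R\times\Sp^2$ is ruled by generators that issue from $\K$.
\item $M$ is a past set with boundary $\scri^+$ in a globally hyperbolic space-time to which $\hg$ extends smoothly. It is a future set with boundary $\scri^-$ in another such space-time.
\end{enumerate}
\end{definition}

We do not require $\scri^+$ to be complete.

\subsection{Scattering functionals}

\subsubsection{Incoming waves}
Linear gravitational waves on Kerr are generated by Hertz potentials \cite{Teu,Chr,Wald}. We regard the line bundle of spin weight $-2$ as a real bundle of rank two, and write $\psi$ for $r$ times the Hertz potential in the Kinnersley tetrad $(\mathbf l,\mathbf n,\mathbf m,\bar{\mathbf m})$. Wald's identity \cite{Wald} reads
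\begin{equation}\label{wald}
\delta\!\Ric(\mathcal H\psi)=\mathcal H'\mathcal T\psi .
\end{equation}
Here $\mathcal H,\mathcal H'$ are stationary differential operators of order two, with coefficients that have at most poles at $x=0$. The rescaled Teukolsky operator $\mathcal T$ is stationary, is smooth up to $\scri^-$, has the principal part of $\square_{\hg}$, and is of the form
\begin{equation}\label{teuk}
\mathcal T=-2\p_v\p_x+\mathcal T'(x,\omega;\,x\p_x,\p_v,\p_\omega).
\end{equation}
Up to a non-zero factor, the principal symbol of $\mathcal H$ at $\xi$ is
\begin{equation}\label{hertz}
\psi\mapsto\re(\psi\,\mathbf p\otimes\mathbf p),\qquad
\mathbf p=\xi(\mathbf m)\mathbf l^\flat-\xi(\mathbf l)\mathbf m^\flat .
\end{equation}
The incoming radiation field of $\mathcal H\psi$ is a constant multiple of $\p_v^2\psi|_{x=0}$.

Let $\B$ be the space of smooth sections $\psi(v,\omega)$ over $\scri^-$ that vanish for $v\le v_0$, for some $v_0>R$, decrease rapidly with all derivatives as $v\to\infty$, and satisfy
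\[
\int v^k\psi(v,\omega)\,dv=0\qquad\text{for all }k\ge0,\ \omega\in\Sp^2 .
\]
The operator $\p_v$ is bijective on $\B$. By \eqref{teuk}, each $\psi\in\B$ is therefore the first coefficient of a unique formal series $\sum x^k\psi^{[k]}$, $\psi^{[k]}\in\B$, that is annihilated by $\mathcal T$. The recursion does not enlarge the angular support, that is, the closure of the projection of the support to $\Sp^2$. We sum the series by Borel's lemma to a rapidly decreasing section $\tilde\psi$ with the same angular support, supported in a thin collar $vx\le\delta$ of $\scri^-$. The incoming wave is
\[
h[\psi]=\mathcal H\tilde\psi .
\]
It solves the linearized Einstein equation to infinite order at $\scri^-$. A triple $\psi_1,\psi_2,\psi_3\in\B$ is \emph{admissible} if the angular supports are pairwise disjoint.

\subsubsection{Scattering solutions}
We describe vacuum metrics by Friedrich's conformal fields $U=(\hg,\Theta,\ms,L,\md)$ and equations \cite{Fri81,VK},
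\begin{equation}\label{cfe}
\begin{gathered}
\nabla d\Theta=-\Theta L+\ms\hg,\qquad d\ms=-L(\nabla\Theta,\cdot),\qquad 2\Theta\ms=\hg(\nabla\Theta,\nabla\Theta),\\
\nabla_aL_{bc}-\nabla_bL_{ac}=\nabla_e\Theta\,\md^e{}_{cab},\qquad\nabla_e\md^e{}_{cab}=0,
\end{gathered}
\end{equation}
where $L$ is the Schouten tensor and $\Theta\md$ the Weyl tensor of $\hg$. We count these last two conditions among the equations \eqref{cfe}. Where $\Theta>0$, the system is equivalent to $\Ric(\Theta^{-2}\hg)=0$.

For a metric $g'$ on $M$, let $U[g']$ be the fields with $\hg=\Omega^2g'$, $\Theta=\Omega$ and $\ms=\frac14\square_{\hg}\Omega+\frac1{24}\Omega\operatorname{Scal}(\hg)$. Their residuals in \eqref{cfe} are linear differential expressions in $\Ric(g')$. The background fields $U_0=U[g]$ are smooth on $\oM$, since the Weyl tensor vanishes on $\scri^\pm$ \cite{Pen,VK}.

We give the three incoming waves amplitudes $\e_1,\e_2,\e_3$ and compute modulo $\e_1^2,\e_2^2,\e_3^2$. A \emph{perturbation} is a sum $U=U_0+\sum_I\e^IU_I$ over the non-empty sets $I\subset\{1,2,3\}$. It is a \emph{scattering solution} for the admissible triple $(\psi_j)$ if it solves \eqref{cfe} and the coefficients of
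\begin{equation}\label{incoming}
U-U\Big[g+\sum_j\e_jh[\psi_j]\Big]
\end{equation}
belong to the space $\F(\oM)$ of Section \ref{sec:spaces}. This means that they are smooth up to $\scri^+$, vanish before the waves arrive, vanish to infinite order at $\scri^-$, and decrease rapidly at $i_0$. The gauge transformations are the formal diffeomorphisms and conformal rescalings with generators in $\F(\oM)$.

\subsubsection{Outgoing radiation}
Fix a direction of observation $\omega_0\in\Sp^2$. Consider the equations
\begin{equation}\label{frame}
\nabla_{\dot c}\dot c=2\kappa^{-1}\ms\,\dot c,\qquad\dot\kappa=-\ms,\qquad\nabla_{\dot c}e_A=0,\quad A=1,2,
\end{equation}
for a curve $c(\tau)$, a scale $\kappa(\tau)$ and two vectors along $c$. In the background we take the solution for which, when $\tau<-R$, the point $c(\tau)\in\scri^+$ has coordinates $(u,\omega)=(\tau,\omega_0)$, $\kappa=1$, and $e_1,e_2$ are a fixed orthonormal pair orthogonal to $\dot c$. We denote this curve by
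\[
\mu:(-\infty,T)\to\scri^+ .
\]
It is a generator of $\scri^+$ parametrized by Bondi time, and $\kappa$ is the rescaling to a Bondi frame. For a scattering solution we take the solution of \eqref{frame} that differs from this one by rapidly decreasing terms as $\tau\to-\infty$. The outgoing radiation field is the $2\times2$ matrix
\[
E_{AB}(\tau)=\kappa^{-1}\md(\dot c,e_A,\dot c,e_B).
\]
It is the leading part of the tidal force on a distant detector, or equivalently the Newman--Penrose quantity $\Psi_4^0$.

\begin{definition}
For $\tau<T$, the scattering functional $S_\tau(\psi_1,\psi_2,\psi_3)$ is the coefficient of $\e_1\e_2\e_3$ in $E(\tau)$.
\end{definition}

\subsection{Main result}

We first show that the definition makes sense.

\begin{theorem}\label{thm:direct}
Let $(M,g)$ have a Kerr infinity. Every admissible triple has a scattering solution, which is unique up to gauge transformations. The functionals $S_\tau$ are well defined and trilinear.
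\end{theorem}

Our main result concerns the region
\[
D=M\cap I^+(\scri^-)\cap I^-(\mu).
\]

\begin{theorem}\label{thm:main}
Let $(M^{(j)},g^{(j)})$, $j=1,2$, be vacuum space-times with the same Kerr infinity $\K$. Let $\mu^{(j)}:(-\infty,T)\to\scri^+$ be their generators in one direction $\omega_0$, where $T\le\infty$. Assume that
\[
S^{(1)}_\tau(\psi_1,\psi_2,\psi_3)=S^{(2)}_\tau(\psi_1,\psi_2,\psi_3)
\]
for all $\tau<T$ and all admissible triples. Then there is a diffeomorphism $\Psi:D^{(1)}\to D^{(2)}$, equal to the identity in $\K$, such that
\[
g^{(1)}=\Psi^*g^{(2)} .
\]
If the functionals agree on all of $\scri^+$, then the regions $M^{(j)}\cap I^+(\scri^-)\cap I^-(\scri^+)$ are isometric.
\end{theorem}

The perturbations vanish outside $J^+(\scri^-)$, and only signals from $J^-(\mu)$ are observed. Thus $D$ is the largest open region that the experiment can probe.

\begin{remark}
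The functionals are coefficients in an expansion in the amplitudes, the classical analogue of tree-level scattering amplitudes. We do not construct exact solutions near $i_0$, and we make no claim about the convergence of the expansion. The terms of order $\e_j^2$, which carry the energy of the individual waves, are not needed. Theorem \ref{thm:main} therefore also applies to any non-linear scattering operator whose third derivative at zero is given by these functionals.
\end{remark}

\subsection{Examples}

Corvino and Schoen \cite{Cor,CS} showed that asymptotically flat vacuum data can be kept unchanged on an arbitrarily large compact set and deformed to Kerr data near infinity. The development then contains a region $\K$, whatever the interior data are. Chru\'sciel and Delay \cite{CD} obtained in this way radiating space-times with a smooth and complete $\scri^+$. Chru\'sciel and Mazzeo \cite{CM} studied examples with many black holes and a smooth piece of $\scri^+$.

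Theorem \ref{thm:main} applies to such developments for as long as $\scri^+$ stays smooth and the completion stays globally hyperbolic. It determines everything outside the event horizons that lies in the future of $\scri^-$. This includes the region inside the photon spheres, where a light ray need not connect infinity to infinity. Knowledge of $\K$ alone does not give this region, because the interior data are not fixed by the Kerr end.

\subsection{Structure of the proofs of the main theorems}

Near $i_0$ the conformal fields have bounded geometry on a cylinder, as in \cite{Fri98}. Weighted energy estimates, in the spirit of \cite{HV}, then solve the conformal equations for errors that vanish to infinite order at $\scri^-$ and $i_0$. The moment conditions in $\B$ and the disjointness of the angular supports make the incoming waves solve the equations up to such an error. This proves Theorem \ref{thm:direct} in Section \ref{sec:direct}.

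In Section \ref{sec:micro} we send in three Gaussian beams. The use of three-wave interactions and beams follows \cite{CLOP,FO,FLO}. The scattering functional is negligible unless the three beams meet. If they meet with a null total momentum, they emit a fourth beam, which we follow to $\scri^+$. Its amplitude is the four-graviton amplitude, known in physics since \cite{DeW}. We compute it for one polarization by reduction to three dimensions.

In Section \ref{sec:main} we identify a point with the set of rays from $\scri^-$ that pass through it, an idea that goes back to the light cone cuts of \cite{KN}. Observation along one curve was first used for semilinear equations in \cite{NOT}. Here the arrival time on $\mu$ labels the points of each ray, and this replaces the usual layer stripping.

\section{Geometric properties and notations}

\subsection{Rays and observation times}

We use the causal notations of \cite{ON} for $\hg$ on $\oM$. By Definition \ref{def:kerr}(ii), the usual compactness and closedness properties of globally hyperbolic manifolds hold in $M\cup\scri^+$ and in $M\cup\scri^-$. We often use that a causal curve which is not a null geodesic can be deformed to a time-like curve with the same endpoints. Since $\K$ is causally convex and $u$ increases in it, the future of a point of $M\cap J^+(\scri^-)$ misses $\K\cap\{u<-R'\}$ for large $R'$.

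A \emph{ray} is a maximal future-directed null geodesic that starts on $\scri^-$ and enters $M$. It includes its endpoint on $\scri^+$, if it has one. The unparametrized rays form a manifold of dimension five. For $q\in M\cap I^+(\scri^-)$, let $\sky(q)$ be the set of rays through $q$. It is an open subset of the sphere of null directions at $q$. For $q\in D$, the earliest observation time is
\[
f(q)=\inf\{\tau\mid q\le\mu(\tau)\}.
\]

\begin{lemma}\label{lem:causal}
\begin{enumerate}[(a)]
\item The function $f$ is finite and continuous, and $q$ is joined to $\mu(f(q))$ by a null geodesic.
\item If a ray does not end on $\mu((-\infty,\tau])$, it leaves $J^-(\mu(\tau))$ within $M$, and so do all nearby rays. Along such a ray, $f$ is strictly increasing as long as $f\le\tau$.
\item Let $q\in M\cap I^+(\scri^-)$. The generators of $\scri^-$ that meet $I^-(q)$ form a non-empty open set. On each of them $J^-(q)$ has a last point, and from it starts a ray that is achronal up to $q$. Such a ray meets no other ray of $\sky(q)$ in $M$ before $q$. In particular, $\sky(q)$ determines $q$.
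\end{enumerate}
\end{lemma}

\begin{proof}
(a) Finiteness follows from the remark on $\K$ above. A causal curve from $q$ to $\mu$, continued along $\mu$, is not a null geodesic. Hence $\{f<\tau\}=D\cap I^-(\mu(\tau))$ is open, while $\{f\le\tau\}=D\cap J^-(\mu(\tau))$ is closed. Since $q\notin I^-(\mu(f(q)))$, a causal curve from $q$ to $\mu(f(q))$ is a null geodesic.

(b) Let $p\in M$ be on the ray. If the ray stays in the compact set $J^+(p)\cap J^-(\mu(\tau))$ while it is in $M$, it must reach $\scri^+$ there. But $\scri^+\cap J^-(\mu(\tau))=\mu((-\infty,\tau])$, because $\scri^+$ is achronal. This proves the first claim, and the claim about nearby rays follows as $J^-(\mu(\tau))$ is closed. If $q<q'$ lie on the ray and $f(q')\le\tau$, the geodesic from $q'$ given by (a) does not continue the ray. So $q\ll\mu(f(q'))$, and $f(q)<f(q')$.

(c) The last point exists by the compactness of causal diamonds. It is not in the open set $I^-(q)$, so it is joined to $q$ by an achronal null geodesic. If another ray through $q$ met this one earlier in $M$, we would obtain a broken causal curve with the same endpoints, contrary to achronality. Thus $q$ is the first point of $M$ common to all rays of $\sky(q)$.
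\end{proof}

\subsection{The neighborhood of space-like infinity}\label{sec:spaces}

We cover $\K$ by two charts $(\nu,\rho,\omega)$ with $0\le\rho<3/2$. In the chart at $\scri^-$ we put $\nu=\log v$ and $\rho=vx$. In the chart at $\scri^+$ we put $\nu=\log(-u)$ and $\rho=-ux$. In both,
\begin{equation}\label{cyl}
\hg=\rho(2-\rho)\,d\nu^2-2\,d\nu\,d\rho+g_{\Sp^2}+O(e^{-\nu}),\qquad\Omega=\rho e^{-\nu},
\end{equation}
where the error is smooth in $(e^{-\nu},\rho,\omega)$. The two functions $\rho$ add up to $2+O(r^{-1}\log r)$, and the transition maps have bounded derivatives. The Weyl tensor of $\hg$ vanishes at $\rho=0$. It also vanishes at $e^{-\nu}=0$, where \eqref{cyl} is conformally flat. So all the background fields, including $\md$, are bounded with all derivatives in these charts.

A \emph{domain} is an open past set $\PP\subset\oM$ that contains $\K\cap\{u\le-R'\}$ for some $R'$. Let $\F(\PP)$ consist of the smooth tensor fields on $\PP$ that are supported in $J^+(\scri^-\cap\{v\ge v_0\})$ for some $v_0>R$ and have the following decay in $\{u\le-R'\}$. For all $N$, all derivatives are $O(\rho^Ne^{-N\nu})$ in the chart at $\scri^-$ and $O(e^{-N\nu})$ in the chart at $\scri^+$.

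The larger space $\G(\PP)$ is defined in the same way, except that its elements need only be smooth off $\scri^-$. In the chart at $\scri^-$, each derivative is $O(\rho^{-k}e^{-N\nu})$ for some $k$ and all $N$. The waves $h[\psi]$ belong to $\G(\oM)$, and $\G\cdot\F\subset\F$.

We also consider families that depend on $\lambda\ge1$, with $v_0$ fixed. A family in $\F(\PP)$ is \emph{negligible} if the above bounds, and all $C^k$ norms on compact sets, are $O(\lambda^{-N})$ for every $N$. On subsets of $M$ the word refers only to the $C^k$ norms on compact sets. A family in $\G(\PP)$ is \emph{moderate} if each of its bounds grows at most polynomially in $\lambda$.

A \emph{wave operator} is an operator on tensor fields whose principal part is that of the d'Alembertian. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:solve}
Let $\W$ be a wave operator for $\hg$ that is smooth on $\oM$, with coefficients bounded with all derivatives in the two charts. Then $\W:\F(\PP)\to\F(\PP)$ is bijective for every domain $\PP$, and $\W^{-1}$ preserves negligible families.
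\end{lemma}

\subsection{The conformal wave equations}

We use Paetz's reduction of \eqref{cfe}, see \cite[Section 3]{Pae} and also \cite{VK}. The gauge is fixed by a reference metric $\hg^\circ$. One requires that the identity be a wave map from $\hg$ to $\hg^\circ$, and that $\operatorname{Scal}(\hg)=\operatorname{Scal}(\hg^\circ)$. There is a system
\begin{equation}\label{cwe}
\hg^{ab}\nabla^\circ_a\nabla^\circ_bU=F(U,\nabla^\circ U),
\end{equation}
with the following properties.
\begin{enumerate}[(W1)]
\item If $U$ satisfies the gauge conditions, the residual of \eqref{cwe} is a linear differential expression in the residuals of \eqref{cfe}.
\item If $U$ solves \eqref{cwe}, the residuals of the gauge conditions and of \eqref{cfe}, with finitely many of their derivatives, satisfy a succession of homogeneous linear wave systems. The third equation in \eqref{cfe} is treated last: its residual has zero differential once the others vanish.
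\item Derivatives of $\md$ occur only in the equation for $\md$, and there only through the tensor wave operator.
\end{enumerate}
These are algebraic identities. Their coefficients are polynomials in the fields, the inverse metrics, the curvature of $\hg^\circ$, and their derivatives. They therefore also hold for perturbations, and $\hg^\circ$ may itself be a perturbation of the background.

Let $\hat P$ be the linearization of \eqref{cwe} at $U_0$. Lemma \ref{lem:solve} applies to $\hat P$ and to the background values of the operators in (W2).

A linearized field is put into the gauge by adding the variation generated by a vector field $X$ and a conformal factor $1+\varpi$. The pair $(X,\varpi)$ has to solve a linear wave system, whose source is the defect in the two gauge conditions. Lemma \ref{lem:solve} applies to this system too.

\section{Existence of scattering functionals}\label{sec:direct}

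\begin{proposition}\label{prop:stab}
Let $U^\circ$ be a perturbation with coefficients in $\G(\PP)$ whose residuals in \eqref{cfe} are in $\F(\PP)$. Then there is a solution $U$ of \eqref{cfe} on $\PP$ such that the coefficients of $U-U^\circ$ are in $\F(\PP)$. Any two such solutions differ by a gauge transformation. If $U^\circ$ is moderate and its residuals are negligible, then $U$ can be chosen so that $U-U^\circ$ is negligible.
\end{proposition}

\begin{proof}
We use the metric of $U^\circ$ as the reference metric. Then $U^\circ$ satisfies the gauge conditions, and by (W1) its residual in \eqref{cwe} is in $\F$. For $W=U-U^\circ$, the coefficient of $\e^I$ in \eqref{cwe} is an equation
\[
\hat PW_I=F_I .
\]
The source $F_I$ consists of this residual and of terms that contain some $W_J$ with $J\subsetneq I$. As $\G\cdot\F\subset\F$, Lemma \ref{lem:solve} gives $W_I\in\F$ by induction on $|I|$. It also gives the last claim.

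The residuals of $U$ in \eqref{cfe} and in the gauge conditions lie in $\F$. Consider the systems of (W2) in turn. A non-zero coefficient of lowest order in $\e$ would solve a homogeneous background wave system in $\F$, which Lemma \ref{lem:solve} excludes. The last residual then has zero differential, and it vanishes because it lies in $\F$. So $U$ solves \eqref{cfe}.

Let $U'$ be a second solution and let $Z\in\F$ be a coefficient of $U'-U$ of lowest order $\e^I$. It solves the linearization of \eqref{cfe}. By Lemma \ref{lem:solve} there is $(X,\varpi)\in\F$ that puts $Z$ into the gauge. By (W1) the result is in the kernel of $\hat P$, so it is zero. The gauge transformation generated by $\e^I(X,\varpi)$ thus removes $Z$, and it changes the higher coefficients by elements of $\F$. Finitely many such steps take $U'$ to $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:direct}]
The waves $h[\psi_j]$ have disjoint supports. Hence, modulo $\e_j^2$,
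\[
\Ric\Big(g+\sum_j\e_jh[\psi_j]\Big)=\sum_j\e_j\,\delta\!\Ric(h[\psi_j]),
\]
and the coefficients on the right are in $\F$ by \eqref{wald}. Proposition \ref{prop:stab} gives the scattering solution and its uniqueness. A different Borel sum changes $h[\psi_j]$ only by an element of $\F$.

Near $\tau=-\infty$, write \eqref{frame} with $\nu=\log(-\tau)$ as the parameter. Since $e^\nu\ms$ is bounded with all derivatives, so are the coefficients of the resulting system. At each order in $\e$ we obtain a linear system of ordinary differential equations with bounded coefficients, and a source that decreases faster than any exponential of $\nu$. It has exactly one solution with such decay. Hence $E$ is defined.

The field $E$ is clearly invariant under diffeomorphisms. To see its conformal invariance, note that \eqref{cfe} and \eqref{frame} give
\[
\frac d{d\tau}\Theta(c)=\kappa^{-1}d\Theta(\kappa\dot c-\nabla\Theta)+2\kappa^{-1}\ms\,\Theta,\qquad
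\nabla_{\dot c}(\kappa\dot c-\nabla\Theta)=\Theta L(\dot c,\cdot)^\sharp .
\]
By rapid decay, $\Theta(c)=0$ and $\kappa\dot c=\nabla\Theta$. Likewise the $e_A$ are orthonormal and orthogonal to $\dot c$. On $\{\Theta=0\}$, the rescaling $(\kappa^2\hg,\kappa\Theta)$ replaces $\nabla\Theta$, $\md$ and $\ms$ by
\[
\kappa^{-1}\nabla\Theta,\qquad\kappa\md,\qquad\kappa^{-1}\ms+\kappa^{-2}d\kappa(\nabla\Theta).
\]
So $\kappa$ is the unique scale along $c$, asymptotic to that of the background, in which $\ms=0$. In this scale $E$ is the tensor $\md(\nabla\Theta,\cdot,\nabla\Theta,\cdot)$ on the quotient $\dot c^\perp/\R\dot c$, written in a parallel orthonormal frame. This description does not depend on the initial scale.

Finally, on a finite-dimensional space of data the Borel sums can be chosen linearly. The coefficient of $\e_1\e_2\e_3$ is then trilinear at every step of the construction.
\end{proof}

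We extend $S_\tau$ to complex data by trilinearity. The above proofs apply to complex coefficients without change. By the uniqueness in Proposition \ref{prop:stab}, $S_\tau$ can be computed from a solution on any domain that contains $\mu(\tau)$.

\section{Microlocal analysis of the scattering functionals}\label{sec:micro}

\subsection{Gaussian beams}

We recall the construction in \cite{Ral}, see also \cite{FO}. A \emph{beam of order $\alpha$} along a null geodesic segment $\gamma$ is a family
\[
e^{i\lambda\theta}b,\qquad b\sim\sum_{k\ge0}\lambda^{\alpha-k}b_k,
\]
with $b$ supported in a thin tube around $\gamma$. On $\gamma$ the phase $\theta$ vanishes, and $d\theta$ is real, non-zero and dual to a tangent vector. Moreover $\im\theta\ge c\dist(\cdot,\gamma)^2$, and $g(d\theta,d\theta)$ vanishes to infinite order on $\gamma$. These conditions are conformally invariant, and such phases exist regardless of conjugate points. A beam is negligible exactly when all $b_k$ vanish to infinite order on $\gamma$.

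Let $\W$ be a wave operator and $F$ a beam of order $\alpha+1$. Then $\W w=F$ is solved, up to a negligible error, by a beam $w$ of order $\alpha$ with the same phase. The Taylor series of its amplitudes obey linear transport equations along $\gamma$, with arbitrary initial values on a transversal hypersurface. If $F=0$ and $\W$ is the tensor d'Alembertian plus a term of order zero, then $b_0|_\gamma$ is a nowhere vanishing multiple of a parallel tensor.

For a metric $g'$ close to $g$, put
\[
V^c=g'^{ab}(\Gamma'^c_{ab}-\Gamma^c_{ab}),\qquad\mathcal R(g')=-2\Ric(g')+\Lie_Vg' .
\]
Then
\[
\mathcal R(g+h)=Ph+\mathcal N(h),
\]
where $P$ is $\square_g$ plus a curvature term and $\mathcal N$ is at least quadratic. Each term of $\mathcal N$ contains at most two derivatives in total, and those with exactly two are the same as in flat space.

The linearization of $V$ is $\dv\check h$, where $\check h=h-\frac12(\operatorname{tr}h)g$. By the Bianchi identity, $V$ satisfies a linear wave equation for $g'$ whose source is the divergence of the trace reversal of $\mathcal R(g')$. In particular, $\dv(Ph)^\vee=\square_g\dv\check h$.

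\subsection{Incoming beams}

\begin{lemma}\label{lem:in}
Let $\gamma$ be a ray and let $q<p$ be points of $\gamma\cap M$. Let $\xi\ne0$ be dual to a tangent vector of $\gamma$ at $q$, and let $A$ be a symmetric tensor at $q$ with $\check A(\xi^\sharp,\cdot)=0$. There are complex data $\psi^\lambda\in\B$, with angular support in a prescribed neighborhood of the generator where $\gamma$ starts, and a moderate family $h$ such that:
\begin{enumerate}[(i)]
\item $h-h[\psi^\lambda]$ vanishes to infinite order on $\scri^-$.
\item Up to a negligible term supported in a thin collar of $\scri^-$, $h$ is a beam of order $0$ along $\gamma$, cut off after $p$. At $q$ it has $d\theta=\xi$ and leading amplitude $A$.
\item Off $J^+(p)$, the tensor $\delta\!\Ric(h)$ is negligible in $\F$. Off $J^+(p)$ and an arbitrarily small neighborhood of $\scri^-$, so is $\dv\check h$.
\end{enumerate}
In any other space-time with the same $\K$, the same $\psi^\lambda$ has a family $h$ with these properties, for any $p$ on the corresponding ray and some $q,\xi,A$.
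\end{lemma}

\begin{proof}
Let $\beta$ be a beam of order $-2$ for $\mathcal T$ along an initial segment of $\gamma$, and let $\beta^{[k]}$ be its Taylor coefficients at $x=0$. By \cite{Dur} there is a Schwartz function $\zeta(v)$, supported in $[0,\infty)$, with integral one and all higher moments zero. Convolution in $v$ gives
\[
\beta^{[k]}-\zeta*\beta^{[k]}\in\B,\qquad\text{and we set}\qquad\psi^\lambda=\beta^{[0]}-\zeta*\beta^{[0]} .
\]
Since $\mathcal T$ is stationary, these sections satisfy the recursion defined by \eqref{teuk} up to negligible errors in $\B$. The inverse of $\p_v$ is continuous on $\B$, so they differ negligibly from the coefficients $(\psi^\lambda)^{[k]}$.

The ray is transversal to $\scri^-$, so $\p_v\theta\ne0$ at its starting point. Integration by parts shows that $\zeta*\beta^{[k]}$ is negligible in the Schwartz topology. By Borel's lemma there is thus a negligible $\beta'$ such that $\beta+\beta'$ has exactly the Taylor series $\sum x^k(\psi^\lambda)^{[k]}$. Near $\scri^-$ we take $h=\mathcal H(\beta+\beta')$. Then (i) holds, and $\delta\!\Ric(h)$ is negligible by \eqref{wald}.

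We next change the gauge on a short segment of $\gamma$ in $M$, close to $\scri^-$. There $\mathcal H\beta$ is a beam of order $0$, with leading amplitude $b_0$. The leading order of $\delta\!\Ric(h)$ shows that $\check b_0(\nabla\theta,\cdot)$ vanishes to infinite order on $\gamma$. So $\dv\check h$ has order $0$, and $\square_gX=-\dv\check h$ is solved by a beam $X$ of order $-1$. We add $\Lie_{\chi X}g$ to $h$, where $\chi$ increases from $0$ to $1$ along the segment. Where $\chi=1$, both $Ph$ and $\dv\check h$ are negligible.

We continue the beam along $\gamma$ by the transport equations of $P$. Then $\dv\check h$ obeys the transport equations of $\square_g$, so it stays negligible. This gives (iii).

It remains to arrange the value $A$. Near $\scri^-$ the ray is not tangent to $\mathbf l$, whose direction becomes tangent to $\scri^-$. Hence $\mathbf p$ in \eqref{hertz} and its conjugate span the complexification of $\xi^\perp/\R\xi$. The tensors $\mathbf p\otimes\mathbf p$ and $\bar{\mathbf p}\otimes\bar{\mathbf p}$, together with the symmetric products of $\xi$ with arbitrary covectors, therefore span $\{A\mid\check A(\xi^\sharp,\cdot)=0\}$. The initial amplitudes of $\beta$ and $X$ are free, and parallel transport preserves this space.

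Everything before the continuation takes place in $\K$, which proves the last claim.
\end{proof}

\subsection{Third order interactions}

Let $\eta$ be the Minkowski metric and let $\xi_1,\xi_2,\xi_3$ be pairwise non-parallel null covectors whose sum $\xi_0$ is null and non-zero. They span a Lorentzian subspace of dimension three. We can therefore write $\eta=\eta_3+dz^2$ with $\xi_j(\p_z)=0$. Put
\begin{equation}\label{pol}
A=2(dz^2-\eta_3).
\end{equation}
Then $\check A=4dz^2$, so $\check A(\xi_j^\sharp,\cdot)=0$ for $j=0,1,2,3$. Let $\phi_j$ be the plane wave with frequency $\xi_j$, equal to $1$ at the origin.

\begin{lemma}\label{lem:flat}
There are unique tensors $A_{jk}$ such that
\[
G=\eta+\sum_j\e_jA\phi_j+\sum_{j<k}\e_j\e_kA_{jk}\phi_j\phi_k
\]
solves $\mathcal R(G)=0$ to second order. Moreover,
\[
\mathcal R(G)=-4\mathfrak a\,A\,\e_1\e_2\e_3\phi_1\phi_2\phi_3
\]
with a number $\mathfrak a\neq0$.
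\end{lemma}

\begin{proof}
Existence and uniqueness hold because $\xi_j+\xi_k$ is not null. As $\xi_0$ is null, adding a constant tensor times $\e_1\e_2\e_3\phi_1\phi_2\phi_3$ to $G$ does not change $\mathcal R(G)$. Up to such a term we look for $G$ in the form $e^{-2\varphi}g_3+e^{2\varphi}dz^2$, with $g_3$ and $\varphi$ independent of $z$. For these metrics,
\[
\Ric(G)=\Ric(g_3)-2\,d\varphi\otimes d\varphi+(\square_{g_3}\varphi)(g_3-e^{4\varphi}dz^2),\qquad V(G)=e^{2\varphi}V(g_3).
\]
Take $\varphi=\sum\e_j\phi_j$ and
\[
g_3=\eta_3+\sum_{j<k}\e_j\e_kH_{jk}\phi_j\phi_k,\qquad
H_{jk}=-2\,\frac{\xi_j\otimes\xi_k+\xi_k\otimes\xi_j}{\xi_j\cdot\xi_k}.
\]
We have $\operatorname{tr}H_{jk}=-4$ and $H_{jk}((\xi_j+\xi_k)^\sharp,\cdot)=-2(\xi_j+\xi_k)$, so $V(g_3)=0$. Hence
\[
\Ric(g_3)=\sum_{j<k}\e_j\e_k(\xi_j\cdot\xi_k)H_{jk}\phi_j\phi_k=2\,d\varphi\otimes d\varphi .
\]
With $l$ denoting the remaining index,
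\[
\square_{g_3}\varphi=g_3^{ab}\p_a\p_b\varphi
=\e_1\e_2\e_3\phi_1\phi_2\phi_3\sum_{j<k}H_{jk}(\xi_l^\sharp,\xi_l^\sharp)
=-4\mathfrak a\,\e_1\e_2\e_3\phi_1\phi_2\phi_3 .
\]
Here, writing $c_l=\xi_j\cdot\xi_k\neq0$,
\[
\mathfrak a=\frac{c_1^2c_2^2+c_2^2c_3^2+c_3^2c_1^2}{c_1c_2c_3}\neq0 .
\]
Since $V(G)=0$, we have $\mathcal R(G)=-2\Ric(G)$, and the claim follows.
\end{proof}

The next lemma describes the wave emitted by a resonant source.

\begin{lemma}\label{lem:emit}
Let $q\in M$, and let $\theta_*$ satisfy $\theta_*(q)=0$ and $\im\theta_*\ge c\dist(\cdot,q)^2$. Assume that $\xi_0=d\theta_*(q)$ is real, null and non-zero. Let $B\sim\sum\lambda^{2-k}B_k$ be supported near $q$. Then the retarded solution of
\[
Pw=e^{i\lambda\theta_*}B
\]
is polynomially bounded in $\lambda$. Away from $q$ it differs negligibly from a beam of order $1/2$ along the future null geodesic $\sigma$ from $q$ tangent to $\xi_0^\sharp$. The leading amplitude on $\sigma$ is a nowhere vanishing multiple of the parallel transport of $B_0(q)$.
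\end{lemma}

\begin{proof}
The bound is the energy estimate. Shrinking the support of $B$ around $q$ changes $w$ negligibly. Choose local coordinates $(t,x')$ centered at $q$, with $t$ a temporal function. By Duhamel's formula, $w=\int w_{t'}\,dt'$ in the future of the support. Here $w_{t'}$ solves the homogeneous equation and vanishes on $\{t=t'\}$, where its time derivative is a non-zero smooth multiple of the source.

There are two null covectors $\xi_+=\xi_0$ and $\xi_-$ at $q$ with the spatial part of $\xi_0$. Let $\sigma_\pm$ be the corresponding geodesics. The beam construction, with $t'$ as an additional transversal variable, gives
\[
w_{t'}=e^{i\lambda\theta_+}b_++e^{i\lambda\theta_-}b_-
\]
up to a negligible error. The amplitudes $b_\pm$ have order $1$, the phases equal $\theta_*$ on $\{t=t'\}$, and
\[
\im\theta_\pm\ge c\,(\dist(\cdot,\sigma_\pm)^2+t'^2).
\]
At $t'=0$, the leading amplitudes on $\sigma_\pm$ are non-zero multiples of the transport of $B_0(q)$.

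Differentiating the eikonal equation in $t'$ shows that $\p_{t'}\theta_\pm$ is constant along $\sigma_\pm$ at $t'=0$. Its value is $(\xi_0-\xi_\pm)(\p_t)$. This is non-zero for the minus sign, so that term has a negligible integral. For the plus sign it is zero, and $\im\p_{t'}^2\theta_+>0$. Complex stationary phase in $t'$, see \cite[Lemma 7.7.8 and Theorem 7.7.12]{Hor}, gives the asserted beam just after $q$. The transport equations and the energy estimate continue it along $\sigma$.
\end{proof}

\subsection{Observation at future null infinity}

\begin{proposition}\label{prop:signal}
Let $y=\mu(\tau)$. Let the rays $\gamma_1,\gamma_2,\gamma_3$ start on three different generators of $\scri^-$, and assume that none ends on $\mu((-\infty,\tau])$. Let $(\psi_j^\lambda)$ be an admissible triple given by Lemma \ref{lem:in} for these rays.
\begin{enumerate}[(a)]
\item If the three rays have no common point in $J^-(y)$, then $S_\tau(\psi_1^\lambda,\psi_2^\lambda,\psi_3^\lambda)=O(\lambda^{-N})$ for all $N$.
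\item Suppose that they have exactly one common point $q$ in $J^-(y)$. Suppose that the sum of the covectors $\xi_j=d\theta_j(q)$ is non-zero and dual to the tangent of a null geodesic $\sigma$ from $q$ to $y$. Suppose also that all three leading amplitudes at $q$ equal \eqref{pol}. Then $\lambda^{-5/2}S_\tau(\psi_1^\lambda,\psi_2^\lambda,\psi_3^\lambda)$ has a non-zero limit as $\lambda\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:causal}(b) we can cut off the beams $h_j$ after points $p_j\in M\setminus J^-(y)$. Up to these points, any two of the rays meet finitely many times, and with different tangents. Let $\PP$ be the complement of the causal futures of the $p_j$ and of those common points of the three segments that lie outside $J^-(y)$. It is a domain, and it contains $J^-(y)$. We may assume that the $h_j$ have disjoint supports near $\scri^-$, including the parts where the gauge is changed in Lemma \ref{lem:in}. We construct an approximate solution on $\PP$.

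\smallskip
{\it Second order.} The coefficient of $\e_j\e_k$ in $\mathcal N(\sum\e_lh_l)$ is negligible except at the points of $\gamma_j\cap\gamma_k$. Near such a point it is $e^{i\lambda(\theta_j+\theta_k)}$ times a symbol of order $2$. There $d(\theta_j+\theta_k)$ is not null. Dividing successively by the principal symbol of $P$, we find $h_{jk}$ which cancels this term up to a negligible error. It is $e^{i\lambda(\theta_j+\theta_k)}$ times a symbol of order $0$, supported near the intersection points. Put
\[
g'=g+\sum_j\e_jh_j+\sum_{j<k}\e_j\e_kh_{jk}.
\]

\smallskip
{\it Third order.} The coefficient of $\e_1\e_2\e_3$ in $\mathcal R(g')$ is negligible except at points common to all three rays. In case (a) we put $h_{123}=0$.

In case (b), this coefficient is $e^{i\lambda(\theta_1+\theta_2+\theta_3)}$ times a symbol of order $2$ near $q$. Its leading term at $q$ is obtained from the $\xi_j$ and $A$ by the same algebraic operations as in flat space. By Lemma \ref{lem:flat} it equals $-4\mathfrak aA$. We cancel it by the solution of Lemma \ref{lem:emit}, which we replace by its beam away from $q$. Call the result $h_{123}$.

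In both cases let $g''=g'+\e_1\e_2\e_3h_{123}$. The coefficients of $\mathcal R(g'')$ of second and third order are negligible in $\PP\cap M$. The first order coefficients of $\mathcal R(g'')$ and $V(g'')$ are negligible wherever two of the waves overlap. By the wave equation for $V$, each higher coefficient of $V$ in turn solves a wave equation with a negligible source. It is supported in the future of a compact subset of $M$, and so it is negligible. With Lemma \ref{lem:in}(iii), we conclude that $\Ric(g'')$ is negligible.

\smallskip
{\it Case (a).} Take $U^\circ=U[g'']$. By Lemma \ref{lem:in}(i) and Proposition \ref{prop:stab}, there is a scattering solution on $\PP$ that differs negligibly from $U^\circ$. Near $\mu((-\infty,\tau])$ we have $U^\circ=U_0$. So all the perturbations of $c$, $\kappa$, $e_A$ and $E$ are negligible.

\smallskip
{\it Case (b).} We must continue the emitted beam up to $\scri^+$. Let $Z$ be the linearization of $U[\,\cdot\,]$ applied to $h_{123}$. Along $\sigma\cap M$, after $q$, the tensors $\delta\!\Ric(h_{123})$ and $\dv\check h_{123}$ are negligible. The variations of $L$, $\ms$ and $\operatorname{Scal}(\hg)$ differ from expressions in $\delta\!\Ric(h_{123})$ by terms with at most one derivative of $h_{123}$. Hence all components of $Z$ except $\md$ have order at most $3/2$.

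Since $\dv\check h_{123}$ is negligible, the defects in the two gauge conditions have order at most $1/2$. They are therefore removed by a beam $(X,\varpi)$ of order $-1/2$. We add the corresponding variation to $Z$, cut off so that it vanishes near $q$. It has order at most $3/2$ in every component.

The $\md$-component of $Z$ has order $5/2$. With $\xi=d\theta$, its leading amplitude is a non-zero multiple of
\begin{equation}\label{weyl}
\xi_a\xi_cA_{bd}+\xi_b\xi_dA_{ac}-\xi_a\xi_dA_{bc}-\xi_b\xi_cA_{ad},
\end{equation}
where $A$ now denotes the transport of \eqref{pol} along $\sigma$. The tensor $A$ defines a form on $\xi^\perp/\R\xi$. This form is non-zero, because $A(\p_z,\p_z)=2$ at $q$.

On the later part of $\sigma\cap M$, the beam $Z$ solves the linearization of \eqref{cfe} and the gauge conditions to infinite order. By (W1), its Taylor series obey the transport equations of $\hat P$. These equations and the eikonal equation are regular at $y$. So we may take $Z$ to be a beam that is smooth up to $\scri^+$. By continuity its residuals vanish to infinite order on $\sigma$ up to $y$, and hence they are negligible.

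By (W3), the components other than $\md$ keep order at most $3/2$, and the leading amplitude of $\md$ is parallel for $\hg$ up to a non-zero factor. At $y$ it therefore still has the form \eqref{weyl}, with $A$ non-zero on $\xi^\perp/\R\xi$.

Apply Proposition \ref{prop:stab} to $U^\circ=U[g']+\e_1\e_2\e_3Z$. Near $\mu((-\infty,\tau])$ the coefficients of first and second order of the solution are negligible. Thus, up to a negligible term, $S_\tau$ is the linearization of $E(\tau)$ applied to $Z$.

The variations of $c,\dot c,\kappa,e_A$ solve linear ordinary differential equations along $\mu$. The sources involve only $\delta\hg$, $\nabla\delta\hg$ and $\delta\ms$. As $\sigma$ is transversal to $\scri^+$, these sources are $O(\lambda^{5/2}e^{-c\lambda(\tau'-\tau)^2})$ at $\mu(\tau')$, and they vanish unless $\tau'$ is near $\tau$. So the variations are $O(\lambda^2)$, and
\[
S_\tau=\kappa^{-1}\,\delta\md(\dot\mu,e_A,\dot\mu,e_B)\big|_y+O(\lambda^2).
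\]
We have $\xi(\dot\mu)\ne0$ at $y$. Adding multiples of $\dot\mu$ to the $e_A$, which does not change the main term, we may assume that $\xi(e_A)=0$. By \eqref{weyl}, the coefficient of $\lambda^{5/2}$ is then a non-zero multiple of $\xi(\dot\mu)^2A(e_A,e_B)$. This matrix is not zero.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We identify the rays of the two space-times by their initial data on $\scri^-$. A ray is \emph{$\tau$-free} if it does not end on $\mu^{(j)}((-\infty,\tau])$ in either space-time. By Lemma \ref{lem:causal}(b) this is an open condition. A ray is \emph{free} if it is $\tau$-free for all $\tau<T$. The rays that end on a curve form a three-parameter family, so almost every ray is free.

\medskip
{\it {\bf Step 1:} The data determine when two rays meet.}

Let $\gamma_1,\gamma_2$ be free rays that start on different generators. Let $F^{(j)}$ be the minimum of $f^{(j)}$ over their intersection points in $D^{(j)}$, with $F^{(j)}=\infty$ if there are none. We claim that
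\begin{equation}\label{pair}
F^{(1)}=F^{(2)} .
\end{equation}
By symmetry it suffices to prove $F^{(2)}\le F^{(1)}$ when $F^{(1)}$ is finite. Let $q$ be the first intersection point in $M^{(1)}$, and fix $\tau'$ with $f^{(1)}(q)<\tau'<T$.

Conjugate points are isolated along a null geodesic. So there are points $\tilde q\in\gamma_1$, arbitrarily close to $q$, that are not conjugate for $\hg$ to the starting point of $\gamma_1$. Choose a ray $\tilde\gamma_2$ through $\tilde q$ close to $\gamma_2$. It is $\tau'$-free. Put $\tau=f^{(1)}(\tilde q)$.

The rays $\gamma_1,\gamma_2$ meet finitely many times in $J^-(\mu^{(1)}(\tau'))$. At all of these points except $q$ we have $f^{(1)}>f^{(1)}(q)$, by Lemma \ref{lem:causal}(b). Near $q$, two distinct geodesics meet at most once. By compactness, $\tilde q$ is therefore the only intersection point of $\gamma_1$ and $\tilde\gamma_2$ in $J^-(\mu^{(1)}(\tau))$.

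Let $\sigma$ be a null geodesic from $\tilde q$ to $\mu^{(1)}(\tau)$. Since the two rays are $\tau'$-free, the directions of $\gamma_1$, $\tilde\gamma_2$ and $\sigma$ at $\tilde q$ are different. They span a three-dimensional space, whose null directions form a circle. Choose a ray $\gamma_3\neq\gamma_1$ through $\tilde q$ with direction on this circle, close to $\gamma_1$. It is $\tau'$-free.

We check that $\gamma_3$ starts on a third generator. Consider the map from a direction at $\tilde q$ to the generator where the ray starts. A vector in the kernel of its differential at $\gamma_1$ gives a Jacobi field that is orthogonal to $\gamma_1$ and vanishes at $\tilde q$. At the starting point, this field is a combination of $\dot\gamma_1$ and the generator. By orthogonality it is a multiple of $\dot\gamma_1$, which non-conjugacy excludes. So the map is injective near $\gamma_1$.

Any three different null directions are linearly independent. A covector dual to $\dot\sigma$ is thus a sum $\xi_1+\xi_2+\xi_3$ of non-zero covectors dual to tangents of $\gamma_1,\tilde\gamma_2,\gamma_3$. Take the data of Lemma \ref{lem:in} with these covectors and the amplitude \eqref{pol}. By Proposition \ref{prop:signal}(b), $S^{(1)}_\tau$ is not negligible on these data. Neither is $S^{(2)}_\tau$, by hypothesis. By Proposition \ref{prop:signal}(a), the three rays have a common point in $J^-(\mu^{(2)}(\tau))$.

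Now let $\tilde q\to q$ and $\tilde\gamma_2\to\gamma_2$. The common points lie on the compact segment $\gamma_1\cap J^-(\mu^{(2)}(\tau'))$. They accumulate at a point of $\gamma_1\cap\gamma_2$, which is not on $\scri^-$ because the starting points differ. At this point $f^{(2)}\le f^{(1)}(q)$. This proves \eqref{pair}.

\medskip
{\it {\bf Step 2:} Correspondence of generic points.}

We call $q'\in D^{(2)}$ a \emph{partner} of $q\in D^{(1)}$ if
\[
\sky^{(1)}(q)\subset\sky^{(2)}(q')\qquad\text{and}\qquad f^{(1)}(q)=f^{(2)}(q').
\]
By Fubini's theorem, for almost every $q\in D^{(1)}$ almost every ray of $\sky^{(1)}(q)$ is free. We show that such a point has a partner.

The starting generator depends smoothly on the direction at $q$, and a smooth map between surfaces takes null sets to null sets. By Lemma \ref{lem:causal}(c), there are therefore two free rays $\gamma,\bar\gamma$ through $q$ that are achronal up to $q$ and start on different generators. They first meet at $q$. By \eqref{pair}, they meet in $M^{(2)}$ at a point $q'$ with $f^{(2)}(q')=f^{(1)}(q)$. By Lemma \ref{lem:causal}(b), $q'$ is the only point of either ray with this value of $f^{(2)}$.

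Any other free ray of $\sky^{(1)}(q)$ starts on a different generator from at least one of $\gamma,\bar\gamma$, and it first meets that ray at $q$. By \eqref{pair} it passes through $q'$. The free rays are dense in $\sky^{(1)}(q)$, so $q'$ is a partner of $q$.

\medskip
{\it {\bf Step 3:} Construction of the map $\Psi$.}

Suppose that $q_k\to q\in D^{(1)}$ and that $q_k$ has a partner $q_k'$. Every ray through $q$ is a limit of rays through $q_k$. The points $q'_k$ lie on these rays in $M^{(2)}$, and in the past of a fixed point of $\mu^{(2)}$. Hence a subsequence converges in $\oM^{(2)}$ to a point $q'$ that lies on every ray of $\sky^{(1)}(q)$. These rays do not all start at one point, so $q'\notin\scri^-$. If also $q'\notin\scri^+$, then $q'$ is a partner of $q$ by the continuity of $f^{(j)}$.

First let $q$ lie on a free ray $\gamma$, and take the $q_k$ as in Step 2. The only points of $\scri^+$ in the past of $\mu^{(2)}$ are those of $\mu^{(2)}$, and $\gamma$ does not end there. So $q$ has a partner $q'\in\gamma$. By symmetry, $q'$ has a partner $q''\in\gamma$ in $D^{(1)}$. As $f^{(1)}(q'')=f^{(1)}(q)$, Lemma \ref{lem:causal}(b) gives $q''=q$. Thus
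\begin{equation}\label{skies}
\sky^{(1)}(q)=\sky^{(2)}(q'),\qquad f^{(1)}(q)=f^{(2)}(q').
\end{equation}

Next let $q\in D^{(1)}$ be arbitrary, and approximate it by points $q_k$ for which \eqref{skies} holds. Suppose that the limit $q'$ is on $\scri^+$. Then $I^-(q')$ contains points of $\K\cap M$ with arbitrarily large $v$. Following ingoing principal null geodesics backwards, we see that it contains points of $\scri^-$ with arbitrarily large $v$. Each of these lies in $I^-(q_k')$ for large $k$. By Lemma \ref{lem:causal}(c), the skies of the $q_k'$ then contain rays that start at unbounded $v$. But these are the skies of the $q_k$, and $v$ is bounded on the past of a compact subset of $M^{(1)}$. This is a contradiction. So $q'\in D^{(2)}$, and \eqref{skies} passes to the limit.

By Lemma \ref{lem:causal}(c), the point $q'$ in \eqref{skies} is unique. We define $\Psi(q)=q'$. The limiting argument just given shows that $\Psi$ is continuous, and by symmetry it is a homeomorphism $D^{(1)}\to D^{(2)}$. By causal convexity, a point of $\K$ has the same sky in both space-times. Hence $\Psi$ is the identity in $\K$.

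\medskip
{\it {\bf Step 4:} Reconstruction of the differentiable and conformal structures.}

Near a point of $D^{(1)}$, choose two different rays $\gamma_q,\bar\gamma_q\in\sky^{(1)}(q)$ that depend smoothly on $q$. In $M^{(2)}$ they meet at $\Psi(q)$ with linearly independent tangents. Since $\Psi$ is continuous, the implicit function theorem shows that this intersection point depends smoothly on $q$. The same holds for $\Psi^{-1}$, so $\Psi$ is a diffeomorphism.

By \eqref{skies}, $\Psi$ maps rays to rays. Thus $d\Psi$ takes an open set of null directions at each point to null directions. An open piece of the light cone determines the cone. It follows that
\[
\Psi^*g^{(2)}=\varphi^{-2}g^{(1)}
\]
with a smooth function $\varphi>0$.

\medskip
{\it {\bf Step 5:} Reconstruction of the metric.}

Both metrics are Ricci flat. As in \cite{Bri}, the conformal change formula for the Ricci tensor gives
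\[
\nabla d\varphi=\tfrac14(\square\varphi)\,g^{(1)} .
\]
Taking the divergence gives $d\,\square\varphi=\frac14\,d\,\square\varphi$, so $\square\varphi$ is locally constant. Every point of $D^{(1)}$ is joined within $D^{(1)}$, by a ray, to the open set $\K\cap D^{(1)}$, where $\varphi=1$. Hence $\square\varphi=0$, then $d\varphi$ is parallel, and finally $\varphi=1$. So $\Psi$ is an isometry.

The map $\Psi$ is characterized by the equality of skies, which does not involve $\omega_0$. If the functionals agree on all generators, the maps obtained from the different generators therefore coincide on their common domains, and so do their inverses. Together they give the last claim of the theorem.
\end{proof}

\appendix
\section{Energy inequality near space-like infinity}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:solve}]
Fix a positive definite fibre metric and a uniformly time-like, future-directed vector field $Y$ on $\K$, both bounded with all derivatives in the two charts. For a tensor field $W$, let $Q$ be the sum of the energy-momentum tensors of its components. Put
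\[
J=-Q(Y,\cdot)^\sharp+|W|^2Y .
\]
This vector field is future-directed and causal, and
\[
|\dv J|\le C\big(|W|^2+|\nabla W|^2+|\W W|^2\big).
\]
Let $\mathfrak t$ be a function such that $-\nabla\mathfrak t-N_0Y$ is future-directed and causal. Then $J\mathfrak t\ge cN_0(|W|^2+|\nabla W|^2)$.

We integrate $\dv(e^{-2\mathfrak t}J)$ over a region such that the flux vanishes on the past boundary and at infinity, and the future boundary is space-like or null. The flux through the future boundary is non-negative. For large $N_0$ we obtain
\begin{equation}\label{energy}
\int e^{-2\mathfrak t}\big(|W|^2+|\nabla W|^2\big)\le C\int e^{-2\mathfrak t}|\W W|^2 .
\end{equation}
The tuple $(W,\nabla W,\dots,\nabla^kW)$ satisfies a system of the same type. So \eqref{energy} holds with any number of derivatives on both sides, if $N_0$ is large depending on that number.

Let $W\in\F(\PP)$. We first use the region $\{v\ge v_0,\ u\le-R',\ \rho\le5/4\}$ in the chart at $\scri^-$, with
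\[
\mathfrak t=N'\log\rho-N\nu .
\]
By \eqref{cyl}, and since $\scri^-$ is null, $\hg(\nabla\rho,\nabla\rho)\le-c\rho$. The vector $-\nabla\rho$ is bounded and future-directed. It follows that $-\rho^{-1}\nabla\rho-c'Y$ is future-directed and causal for a fixed $c'>0$. As $\nabla\nu$ is bounded, $\mathfrak t$ is an allowed weight whenever $N'$ is large compared with $N$ and $N_0$. The fluxes at $\rho=0$ and $\nu=\infty$ vanish because $W\in\F$. Thus \eqref{energy} holds with the weight $\rho^{-2N'}e^{2N\nu}$.

We next use the chart at $\scri^+$, with
\[
\mathfrak t=-N(\nu+\rho).
\]
This function increases to the future, and by \eqref{cyl} the gradient of $\nu+\rho$ is uniformly time-like. We apply \eqref{energy} to $\chi(\rho)W$, where $\chi=1$ for $\rho\le1$ and $\chi=0$ for $\rho\ge5/4$. The commutator term is controlled by the first estimate, and $\scri^+$ is part of the future boundary.

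By Sobolev's inequality, every seminorm of $W$ in $\{u\le-R'\}$ is now bounded by finitely many seminorms of $\W W$. The remaining part of the support lies in the future of the set $\K\cap\{u=-R',\ v\ge v_0\}$, which is compact in $M\cup\scri^+$. There we use the standard estimates in the globally hyperbolic extension of Definition \ref{def:kerr}(ii). They involve only causal pasts, and hence only the values of $\W W$ in $\PP$. So every seminorm of $W$ in $\F(\PP)$ is bounded by finitely many seminorms of $\W W$. This proves injectivity and the claim about negligible families.

For surjectivity, let $F\in\F(\PP)$. In $\K$, multiply $F$ by a cut-off function of $u/n$ that vanishes for $u\le-2n$ and equals one for $u\ge-n$. The resulting sources $F_n$ converge to $F$ in $\F(\PP)$, by the decay at $\scri^-$ and $i_0$. Each $F_n$ is supported in the future of a compact subset of $M\cup\scri^+$. It therefore has a retarded solution $W_n$, which is smooth up to $\scri^+$ and vanishes for $u\le-2n$. By the estimates above, $W_n$ converges in $\F(\PP)$ to a solution of $\W W=F$.
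\end{proof}

\end{document}
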